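\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[body={5.5in,8in},top=1.5in,left=1.5in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}[cor]{Lemma}
\newtheorem{prop}[cor]{Proposition}
\numberwithin{cor}{section}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\BUC}{BUC}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hb}{\overline H}

\begin{document}

\title[Homogenization without coercivity]{Stochastic homogenization of noncoercive viscous Hamilton-Jacobi equations in compressible environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

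\begin{abstract}
We prove almost sure homogenization for convex viscous Hamilton-Jacobi equations with no coercivity, incompressibility, orientation or smallness assumption. The Hamiltonian need only dominate $s|p|-b(y,\omega)\cdot p$, up to a constant, where $b$ is a lattice-isotropic drift of arbitrary strength built from independent uniform variables and $s>0$ is arbitrarily small. The result is unconditional in the plane. In higher dimensions we also assume that the diffusion with drift $b$ is not almost space filling. The effective Hamiltonian is coercive. In particular, the viscous G-equation has a positive effective flame speed however strong and compressible the flow is. The main step shows that an arbitrarily weak control steers a diffusion through a strongly disordered environment in linear time. This is false in one dimension, and false without viscosity.
\end{abstract}

\maketitle

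\section{Introduction}

This paper concerns the limit $\ep\to0$ in
\begin{equation}\label{HJ}
\left\{\begin{aligned}
&u^\ep_t-\ep\Delta u^\ep+H(Du^\ep,\tfrac x\ep,\omega)=0&&\mbox{in }\Rd\times(0,\infty),\\
&u^\ep=u_0&&\mbox{on }\Rd\times\{0\},
\end{aligned}\right.
\end{equation}
when the random Hamiltonian is convex but \emph{not coercive}. Its only lower bound is
\begin{equation}\label{Hlow}
H(p,y,\omega)\geq s|p|-b(y,\omega)\cdot p-C_0,
\end{equation}
where $b$ is a bounded random vector field and $s>0$ may be as small as we please compared with $b$. Nothing is assumed about the divergence of $b$. The model problem is the viscous G-equation
\begin{equation}\label{Geq}
u^\ep_t-\ep\Delta u^\ep-b(\tfrac x\ep,\omega)\cdot Du^\ep+s|Du^\ep|=0
\end{equation}
for a flame with laminar speed $s$ in the flow $-b$. More generally, \eqref{HJ} is the Bellman equation of a diffusion whose drift the controller can change at least slightly.

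We prove (Theorem~\ref{MAIN}) that $u^\ep$ converges almost surely to the solution of
\begin{equation}\label{HJeff}
u_t+\Hb(Du)=0\ \mbox{ in }\Rd\times(0,\infty),\qquad u(\cdot,0)=u_0,
\end{equation}
and that the deterministic Hamiltonian $\Hb$ \emph{is} coercive. The reason is a large-scale Lipschitz estimate (Theorem~\ref{LIP}), which does not involve convexity of $H$. Both viscosity and the assumption $d\geq2$ are needed for this estimate. Without viscosity, one strong sink of $b$ traps the controlled particle forever. In one dimension, a centered random drift keeps zero speed under a small bias, as is classical for random walks \cite{So}.

\medskip

Stochastic homogenization of convex Hamilton-Jacobi equations goes back to Souganidis \cite{S} and Rezakhanlou and Tarver \cite{RT} and, with viscosity, to Lions and Souganidis \cite{LS2} and Kosygina, Rezakhanlou and Varadhan \cite{KRV}. Our starting point is the work of Armstrong and Souganidis \cite{AS}, who weakened uniform coercivity to $H\geq c|p|^\gamma-V(y,\omega)$ with an unbounded potential $V$. Coercivity was allowed to degenerate further by Armstrong and Tran \cite{AT} and by Bazaes, Mielke and Mukherjee \cite{BMM}. In all of these works $H\to\infty$ as $|p|\to\infty$ at almost every point of the domain, and Lipschitz estimates come from local arguments. The same is true of the nonconvex theory of Armstrong and Cardaliaguet \cite{AC}.

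The results we know for noncoercive Hamiltonians in static random media rest on one of two structures. The first is incompressibility, which gives controllability through the isoperimetric inequality. For the inviscid G-equation see Nolen and Novikov \cite{NN}, Cardaliaguet and Souganidis \cite{CS}, Burago, Ivanov and Novikov \cite{BIN}, and the survey \cite{XYR}. Cooperman \cite{Co} allowed a small divergence. The second is orientation, meaning that all admissible velocities point into a half-space; see Davini, Saona and Ziliotto \cite{DSZ}.

Neither structure is present here. In general there is also no known invariant measure, and no homogenization theorem is known for the uncontrolled operator $\Delta+b\cdot D$. For isotropic drifts such theorems are available at small disorder in $d\geq3$, by Bricmont and Kupiainen \cite{BK} and Sznitman and Zeitouni \cite{SZ}. The recent proof of the ballisticity conjecture for random walks \cite{OAI} starts from directional transience, which we do not have.

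\medskip

We state the limits of the result plainly. We assume that $b$ is isotropic under the lattice symmetries and depends continuously on independent uniform variables, so atomic laws are not covered. For $d\geq3$ we need hypothesis \eqref{thin}, a weak quantitative form of transience. We expect that it always holds, but we have not been able to remove it.

\medskip

Section~\ref{PL} contains the assumptions, and Section~\ref{MR} the theorems and the plan of their proofs. Controllability with polynomially small probability is proved in Section~\ref{PC} and is improved to a uniform drift in Section~\ref{DR}. The Lipschitz estimate is proved in Section~\ref{LE} and homogenization in Section~\ref{PH}. Appendix~\ref{A} collects four lemmata.

\section{Preliminaries}\label{PL}

\subsection{Notation and conventions}
Throughout, $d\geq2$. Open balls are $B(x,r)$ and $B_r=B(0,r)$. The constants $C,c>0$ change from line to line and depend neither on $\omega$ nor on the large parameter $W$ used below. We write $\Prob,\E$ for the environment and $P,E$ for a diffusion in a fixed environment.

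\subsection{The random medium}
Let $\Omega=([0,1]^n)^{\Z^d}$, let $\Prob$ be the product of Lebesgue measures, and let $(\tau_z\omega)_x=\omega_{x+z}$. A field $f$ is \emph{stationary} if $f(y,\tau_z\omega)=f(y+z,\omega)$ for $z\in\Z^d$. We write $\|\omega-\omega'\|$ for the supremum distance over all scalar coordinates, and $A^\eta$ for the set of environments within this distance $\eta$ of a point of $A$.

\subsection{Assumptions on the coefficients}
Fix $M\geq1$ and $\ell\geq d$. The drift $b:\Rd\times\Omega\to\Rd$ is stationary, bounded by $M$, $M$-Lipschitz in $y$, and
\begin{equation}\label{bloc}
|b(y,\omega)-b(y,\omega')|\leq M\max_{|z-y|\leq\ell}|\omega_z-\omega'_z|_\infty.
\end{equation}
It is lattice-isotropic:
\begin{equation}\label{iso}
g^{-1}b(g\,\cdot)\mbox{ has the law of $b$, for every signed permutation matrix }g.
\end{equation}
The Hamiltonian is measurable, stationary and convex in $p$. It satisfies \eqref{Hlow} for some $s>0$ and $C_0\geq 0$, as well as $|H(0,y,\omega)|\leq M$ and
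\begin{equation}\label{Hlip}
|H(p,y,\omega)-H(p',y',\omega')|\leq M|p-p'|+M(1+|p|)\big(|y-y'|+\|\omega-\omega'\|\big).
\end{equation}

Let $\mathcal R$ be the set of lattice points within distance $\ell+1$ of the whole trajectory of the diffusion with generator $\Delta+b\cdot D$ started at $0$. Its largest mean density at scale $W$ is
\[
\Phi(W):=\sup_{z\in\Z^d}W^{-d}\,\E E\big[\#\big(\mathcal R\cap(z+[0,W)^d)\big)\big].
\]
If $d\geq3$, and only then, we assume
\begin{equation}\label{thin}
\liminf_{W\to\infty}\Phi(W)\log W=0.
\end{equation}
For Brownian motion, $\Phi(W)$ is of order $W^{2-d}$. By Nash's heat kernel bound, $\Phi(W)\leq CW^{2-d}$ also holds whenever $b=-D\phi+e^\phi j$ with $\phi$ bounded and $\operatorname{div}j=0$. This includes potential flows with arbitrarily large bounded potential.

A basic example satisfying \eqref{bloc} and \eqref{iso} is $b(y)=\sum_z\psi(y-z)\xi_z$, where $\psi$ is a radial Lipschitz bump and the $\xi_z$ are independent and uniform in an arbitrarily large centered cube. This field has sinks and sources everywhere.

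\subsection{Controlled diffusions}
An \emph{$s$-control} is a progressively measurable process with $|a_t|\leq s$. It may depend on all of $\omega$, and it drives
\[
dX_t=(b(X_t,\omega)+a_t)\,dt+\sqrt2\,dB_t.
\]
Controls are concatenated at stopping times in the usual way. Put $\mathcal L_sh:=\Delta h+b\cdot Dh+s|Dh|$.

We use the following standard facts; see \cite{FS,GT}. On a bounded open set with the exterior cone property, the Dirichlet problem $\mathcal L_sh=0$ with continuous data has a unique solution, and comparison holds. The solution is the largest expected boundary value, which is attained by the feedback $sDh/|Dh|$. By the maximum principle, every point of $\{h>t\}$ is joined to the boundary by a path in $\{h>t\}$, and likewise for $\{h<t\}$. Linear operators with bounded measurable drift satisfy Harnack's inequality and $W^{2,q}$ estimates. In a fixed bounded domain, their expected exit times are bounded above, and their hitting probabilities of a fixed ball are bounded below on compact subsets, uniformly in the drift.

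\section{The main results and proof overview}\label{MR}

All the hypotheses of Section~\ref{PL} are in force.

\begin{thm}\label{MAIN}
There are a convex Lipschitz function $\Hb:\Rd\to\R$ and a constant $c>0$ with
\begin{equation}\label{coer}
\Hb(p)\geq c|p|-C_0,
\end{equation}
such that, almost surely, for every $u_0\in\BUC(\Rd)$ the solution of \eqref{HJ} converges locally uniformly to the solution of \eqref{HJeff}. In particular, \eqref{Geq} homogenizes for every $s>0$, and its effective flame speed is positive in every direction.
\end{thm}

Here solutions are understood to be bounded on finite time intervals. Write $Q_z:=Lz+[-\frac L2,\frac L2]^d$.

\begin{thm}\label{LIP}
For all $s>0$ and $\gamma<\infty$ there are an integer $L$ and a random variable $\K\geq1$ with $\E\K^\gamma<\infty$ such that the following holds almost surely. Suppose $u$ is locally Lipschitz, grows at most linearly and satisfies, for some $\Lambda\geq0$,
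\begin{equation}\label{sub}
-\Delta u-b\cdot Du+s|Du|\leq\Lambda\quad\mbox{in the sense of distributions in }\Rd.
\end{equation}
Then $|\max_{Q_z}u-\max_{Q_0}u|\leq\Lambda\K$ whenever $|z|_\infty\leq1$.
\end{thm}

\begin{cor}\label{HIT}
For every $s>0$ there is an $s$-control for which the hitting time $\tau$ of $\overline B_1$ satisfies $\E E_x[\tau]\leq C(1+|x|)$ for all $x$.
\end{cor}

The control is used in two ways. It pushes the particle, and it also imitates every environment $\omega'$ with $\|\omega-\omega'\|\leq s/M$. The second use brings in isoperimetric inequalities on $\Omega$, in the same way as sprinkling does in percolation.

At a large scale $R$, isotropy and a Doob transform give many \emph{launch sites}, from which the controller gains a mean displacement $cR$ in a prescribed direction. The difficulty is that the particle is never at a typical point. The flow may compress it onto a thin set which avoids all launch sites. We must show that from \emph{every} point it can reach a launch site within distance $o(R)$.

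Concentration of measure shows that a target at distance $W$ can be reached with probability $W^{-a}$, where $a$ is large. Under \eqref{thin}, the inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}, used as in \cite{DRT}, puts a launch site in every cube of side $W$ even when $R$ is a high power of $W$. Repeated attempts then succeed.

In the plane we use a dichotomy. Either all paths are so tortuous that there is again room for $W^a$ attempts, or some oblong parallelogram can be crossed with a fixed probability. In the second case a sharp threshold argument produces such crossings everywhere, and they can be glued. The combination of sharp thresholds with Russo-Seymour-Welsh gluing is due to Bollob\'as and Riordan \cite{BR}. The deduction of tortuosity from the absence of thin crossings is in the spirit of Aizenman and Burchard \cite{AB}.

A percolation argument then gives Theorem~\ref{LIP}; good cubes were used for the G-equation in \cite{Co}. Theorem~\ref{MAIN} follows from the subcorrector method of \cite{LS3,AS}, with a sharp threshold replacing the subadditive ergodic theorem.

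In Sections~\ref{PC}--\ref{LE} only $b$ and $s$ appear. There we assume without loss that $s\leq1$, and we set $\eta:=s/2M$.

\section{Controllability with polynomial probability}\label{PC}

\begin{prop}\label{poly}
There are integers $a,C_1$ such that, for large $W$, the following holds with probability at least $1-W^{-1}$. For all $x,y\in B_{10dW}$, some $\frac s2$-control brings the diffusion from $x$ to $\overline B(y,1)$, before it leaves $B_{C_1W}$, with probability at least $W^{-a}$.
\end{prop}

\begin{proof}
Let $K_z:=\overline B(z,d)$. Let $h_z(\omega)$ be the probability that the uncontrolled diffusion from $0$ hits $K_z$ before leaving $B_{3W}$, and put
\[
S:=\{z\in\Z^d:|z|\leq W+d,\ \E h_z\geq W^{-d-1}\}.
\]
This set contains $0$ and is invariant under signed permutations.

\emph{Step 1: A bounded number of steps from $S$ suffices.} By a union bound, with positive probability the diffusion reaches $\partial B_W$ without meeting any $K_z$ with $z\notin S$. So there is a path from $0$ to $\partial B_W$ which stays within distance $d$ of $S$. By symmetry, we may assume that the first coordinate of its endpoint is at least $W/\sqrt d$.

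Concatenate $k$ translates, taken alternately of this path and of its image under $\operatorname{diag}(1,-1,\dots,-1)$. Adjoin the negative of the result. We get a path $\Gamma_1$ which stays within distance $kd$ of the $k$-fold sumset $kS$. Along it the first coordinate runs from $-kW/\sqrt d$ or less to $kW/\sqrt d$ or more, and the other coordinates are bounded by $2W$. Construct $\Gamma_2,\dots,\Gamma_d$ in the same way for the other axes.

By the Poincar\'e-Miranda theorem, $\Gamma_1+\dots+\Gamma_d$ covers $B_{21dW}$ for a suitable $k=k(d)$. Thus every point of this ball is within bounded distance of a sum of $dk$ elements of $S$.

\emph{Step 2: Each step is available in almost every environment.} Fix $z\in S$. The event $A:=\{h_z\geq\frac12W^{-d-1}\}$ has probability at least $\frac12W^{-d-1}$. Lebesgue measure on a cube has dimension-free Gaussian concentration for the Euclidean distance \cite{L}, that is,
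\[
\Prob[A]\,\Prob[\dist_{\ell^2}(\cdot,A)\geq t]\leq Ce^{-ct^2}.
\]
Hence, outside an event of probability $W^{-3d-1}$, there is $\omega'\in A$ with $\sum_x|\omega_x-\omega'_x|^2\leq C\log W$. At most $C\eta^{-2}\log W$ sites satisfy $|\omega_x-\omega'_x|_\infty>\eta$. Call them exceptional.

Choose $r\in[3W,4W]$ so that $\partial B_r$ is at distance at least $10\ell$ from all exceptional sites. Use the control $b(\cdot,\omega')-b(\cdot,\omega)$ outside the balls of radius $\ell$ around the exceptional sites, and no control inside them. By \eqref{bloc} this is an $\frac s2$-control. The resulting drift differs from $b(\cdot,\omega')$ only in these balls.

Apply Lemma~\ref{local} once for each ball. The controlled diffusion from $0$ hits $K_z$ before leaving $B_r$ with probability at least $C^{-C\eta^{-2}\log W}W^{-d-1}\geq W^{-C}$. By Harnack's inequality the same holds from every point of $K_0$.

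By stationarity and a union bound, Step 2 holds simultaneously for all $z\in S$ and all lattice starting points in $B_{CW}$, with probability at least $1-W^{-1}$. Concatenate the $dk$ steps given by Step 1. The remaining bounded distances cost a constant factor.
\end{proof}

\section{A drift from every starting point}\label{DR}

\begin{prop}\label{drift}
There is $\beta>0$ with the following property. For all $K\geq1$ and $\zeta>0$ there are arbitrarily large integers $R$ for which, with probability at least $1-\zeta$, the following holds. For every $x\in B_{KR}$ and every unit vector $e$, there are an $s$-control and a stopping time $\tau$ such that $X[0,\tau]\subseteq B(x,2R)$ and
\[
E_x[e\cdot(X_\tau-x)]\geq\beta R.
\]
\end{prop}

\subsection{Launch sites}
Fix a unit vector $e$ and $\theta\in(0,1]$. For $z\in\Z^d$, let $\tau$ be the exit time of the uncontrolled diffusion from $B(z,R)$, and put
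\[
g_z(x,\omega):=E_x\big[\exp\big(\theta e\cdot(X_\tau-z)/R\big)\big].
\]
Interior and boundary $W^{2,q}$ estimates on unit balls give $|D\log g_z|\leq C\theta$, uniformly in $R\geq1$. Fix $\theta$ so small that $2|D\log g_z|\leq s/2$. By \eqref{iso}, under $\E E_z$ the variable $e\cdot(X_\tau-z)/R$ is symmetric with second moment $1/d$. Hence
\begin{equation}\label{ann}
\E g_z(z)\geq1+\theta^2/2d,\qquad\Prob\big[g_z(z)\geq1+\theta^2/4d\big]\geq c.
\end{equation}

Call $z$ a \emph{launch site} for $\omega$ if $g_z(z,\omega')\geq1+\theta^2/4d$ for some $\omega'$ with $\|\omega-\omega'\|\leq\eta$. Choose such an $\omega'$, define $\beta_0$ by $2\theta\beta_0=\log(1+\theta^2/4d)$, and put
\[
G_z:=\{x\in B(z,R):\log g_z(x,\omega')\geq\theta\beta_0\}.
\]
Under the $s$-control $b(\cdot,\omega')-b(\cdot,\omega)+2D\log g_z(\cdot,\omega')$, the process $\log g_z(X_t,\omega')$ is a submartingale. Therefore, under this control,
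\begin{equation}\label{launch}
E_x[e\cdot(X_\tau-z)]\geq\beta_0R\qquad\mbox{for }x\in G_z.
\end{equation}
By the maximum principle and the gradient bound, there is a constant $\rho\in(0,1)$ such that
\begin{equation}\label{tube}
G_z\mbox{ contains the closed $\rho$-neighborhood of a path from $z$ to }\partial B(z,R/2).
\end{equation}

\begin{lem}\label{reach}
There are $c_1>0$ and a sequence of pairs $(R',R)$, with $R\to\infty$ and $R'/R\to0$, with the following property. For each $e$ and $K$, with probability tending to one, from every $x\in B_{KR}$ some $s$-control reaches
\[
\textstyle\bigcup\{G_z:z\in B(x,2R')\mbox{ is a launch site}\}
\]
before leaving $B(x,R')$, with probability at least $c_1$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{drift}]
Use the control of Lemma~\ref{reach}. If it fails, stop. If it succeeds, continue with the control in \eqref{launch}. The mean displacement in the direction $e$ is at least $c_1\beta_0R-2R'$. Apply this to a finite $(c_1\beta_0/8)$-net of directions, and take $\beta=c_1\beta_0/2$.
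\end{proof}

\subsection{Proof of Lemma~\ref{reach} for $d\geq3$}
Let $W\to\infty$ along integers with $\Phi(W)\log W\to0$. Put $R'=W^{a+3}$ and $R=W^{a+4}$.

Consider the following randomized algorithm. Choose $z$ uniformly in $\Z^d\cap[0,W)^d$ and sample a Brownian path. Run the uncontrolled diffusion from $z$ until it leaves $B(z,R)$, reading a site when the path first comes within distance $\ell+1$ of it. Output $Z=\exp(\theta e\cdot(X_\tau-z)/R)$.

By stationarity, each site is read with probability at most $\Phi(W)$. The conditional mean of $Z$ given $\omega$ is the average of the numbers $g_z(z,\omega)$. By \eqref{ann} and Lemma~\ref{tree}, the cube $[0,W)^d$ contains a launch site with probability at least $1-\exp(-c/\Phi(W))$. The error is smaller than every power of $W^{-1}$. So, with probability tending to one, every cube $Wz+[0,W)^d$ meeting $B_{2KR}$ contains a launch site.

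Call such a cube \emph{open} if the conclusion of Proposition~\ref{poly} holds around $Wz$. These events have a bounded range of dependence in $z$, and each has probability at least $1-W^{-1}$. Consider the sets of at least $W$ cubes which meet $B_{2KR}$ and are connected by steps of length at most $C_1+2d$. There are at most $C^j$ connected sets of $j$ cubes containing a given cube. Hence, with probability tending to one, at least half of the cubes in every such set are open.

Now make successive attempts. An attempt starting in the cube indexed by $z$ lasts until the exit from $B(Wz,C_1W)$. If the cube is open, the attempt aims at the $\rho$-ball around a launch site in that cube. It then succeeds with conditional probability at least $cW^{-a}$. Before the diffusion leaves $B(x,R'/2)$, attempts start in at least $cR'/W$ distinct cubes, and at least half of these are open. Since $R'/W=W^{a+2}$, the probability of success tends to one. \qed

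\subsection{Proof of Lemma~\ref{reach} for $d=2$}
Let $\kappa$ be given by Lemma~\ref{thr} for our $\eta$, and put
\[
\alpha=\kappa/20,\qquad R'=W^{1+3\alpha},\qquad R=\lfloor W^{1+4\alpha}\rfloor,\qquad U=B_{W^{1+5\alpha}}.
\]
The ball $U$ contains $O(W^{10\alpha})$ points of $W\Z^2$. By \eqref{ann}, Lemma~\ref{thr} with $N=W$, and Proposition~\ref{poly}, with probability tending to one:
\begin{enumerate}
\item[(a)] every point of $U$ is within distance $5W$ of a launch site;
\item[(b)] the conclusion of Proposition~\ref{poly} holds around every point of $U\cap W\Z^2$.
\end{enumerate}
We work on this event.

Let $c_*$ and $u_1,\dots,u_4$ be as in Lemma~\ref{path}, and put $\lambda=50/c_*$. Fix an integer $m$, large enough for that lemma, with $(m/4)^\alpha\geq\lambda^{2(a+1)}$. Put
\[
r_j=\lambda^jW^{1+\alpha},\qquad\mu_j=\frac{r_j}{2000m},\qquad J=\Big\lfloor\frac{\alpha\log W}{\log\lambda}\Big\rfloor.
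\]
Then $r_J\leq W^{1+2\alpha}$, and $(m/4)^J\geq W^{a+1}$ for large $W$.

A \emph{plank} of level $j$ is a parallelogram
\[
P=\{y:A_1<u\cdot y<A_2,\ A_1'<u'\cdot y<A_2'\},
\]
where $u,u'$ are nonparallel vectors among the $\pm u_k$ and the four constants lie in $\mu_j\Z$. We require that its length $L_1=A_2-A_1$ and its width $L_2=A_2'-A_1'$ satisfy $L_2+90\mu_j\leq L_1\leq2r_j$. Its \emph{rear} and \emph{front} are the parts of $\overline P$ where $u\cdot y\leq A_1+\mu_j$ and $u\cdot y\geq A_2-\mu_j$.

At most $Cm^4$ planks of level $j$ meet a given ball of radius $r_j$. Put $c_0=1/(2Cm^4)$. A plank, or a translate of one, is \emph{$s$-crossed} if the solution of
\[
\mathcal L_sh=0\ \mbox{ in }P,\qquad h=(u\cdot y-A_2+\mu_j)_+/\mu_j\ \mbox{ on }\partial P
\]
satisfies $h\geq c_0$ somewhere in the rear. Let $\mathcal T$ be the event that some plank of level $1\leq j\leq J$ meeting $U$ is $\frac s2$-crossed. For each $W$, one of the following two cases holds.

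\medskip

\emph{Case 1: $\Prob[\mathcal T]\leq W^{-\alpha}$.} We work outside $\mathcal T$. Let $B(x,r_j)\subseteq\frac12U$ with $j\geq1$, and run any $\frac s2$-control from $x$ until the exit from $B(x,r_j/2)$. We claim that alternative (i) of Lemma~\ref{path}, with $r=r_j/2$, has probability at most $\frac12$.

Suppose that (i) occurs at time $t$. Then, for suitable $u,u'$, the range $[a_1,a_2]$ of $u\cdot X$ on $[0,t]$ is longer than the range of $u'\cdot X$ by at least $100\mu_j$. Changing the sign of $u$ if needed, we may assume that $a_1$ is attained before $a_2$. Choose grid values $A_1\in[a_1-\mu_j,a_1)$ and $A_2\in(a_2-\mu_j,a_2]$. Let $(A_1',A_2')$ be the smallest open grid interval containing the range of $u'\cdot X$. These values define a plank. After its first visit to the rear of this plank, $X$ leaves it through the side $u\cdot y=A_2$. For a fixed plank this has probability at most $c_0$, because the plank is not $\frac s2$-crossed. A union bound proves the claim.

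We define attempts recursively. An attempt of level $j$ from $x$ is an $\frac s2$-control run until the exit from $B(x,r_j)$. It succeeds if it reaches the $\rho$-ball around a launch site. At level $0$ we use (a) and (b). An attempt of level $j+1$ consists of successive attempts of level $j$. Let $q_j$ be the infimum of the success probability over all $x$ with $B(x,r_j)\subseteq\frac12U$. Then $q_0\geq W^{-a-1}$.

Consider an attempt of level $j+1$ from $x$, and let $q$ be its success probability. By the claim, alternative (ii) of Lemma~\ref{path} holds with probability at least $\frac12$. Each of the $m$ intervals in (ii) carries a path of diameter at least $c_*r_{j+1}/2>2r_j$, so an attempt of level $j$ begins inside it. Thus, with probability at least $\frac12$, at least $m$ attempts of level $j$ begin before the exit from $B(x,r_{j+1}/2)$. All of them end within $B(x,r_{j+1})$. Decomposing according to the first success among the first $m$ attempts gives $q\geq mq_j(\frac12-q)$. Hence
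\[
q_{j+1}\geq\min\{1/4,\ mq_j/4\},
\]
and so $q_J\geq\frac14$. This proves the lemma in Case 1.

\medskip

\emph{Case 2: $\Prob[\mathcal T]>W^{-\alpha}$.} At most $W^{11\alpha}$ planks occur in the definition of $\mathcal T$. So one of them, say of level $j$, is $\frac s2$-crossed with probability at least $W^{-\kappa}$. By \eqref{iso}, the same is true of its images under lattice symmetries and lattice translations. Write $r=r_j$ and $\mu=\mu_j$, and note that $\mu/W\to\infty$.

Some lattice symmetry exchanges the lines $\R u$ and $\R u'$. In the coordinates $\xi=(u\cdot y,u'\cdot y)$, the images of our plank therefore include rectangles of size $L_1\times L_2$ pointing left, right, up and down. A plank which is $\frac s2$-crossed in $\omega'$ is $s$-crossed in $\omega$ whenever $\|\omega-\omega'\|\leq\eta$. By Lemma~\ref{thr} and a union bound, with probability tending to one:
\begin{enumerate}
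\item[(c)] for every $y\in U$ and each of the four orientations, there is an $s$-crossed rectangle whose center is within $\mu$ of $y$ in each coordinate.
\end{enumerate}

From now on we use the coordinates $\xi$, and we put $\nu=L_2/2+\mu$. Consider the box
\[
\{|\xi_1-y_1|\leq\nu+2\mu,\ |\xi_2-y_2|\leq\nu\}.
\]
A \emph{vertical bar at $y$} is a path in this box joining top to bottom. A \emph{horizontal beam at $y$} is a path in it joining left to right. Horizontal bars and vertical beams are defined by exchanging the coordinates. Three facts are immediate:
\begin{itemize}
\item a horizontal beam at $y$ meets every vertical bar at $y$;
\item it contains a horizontal bar at every $y'$ with $|y'-y|_\infty\leq2\mu$;
\item every path of $\ell^\infty$-diameter $2\nu$ contains a bar.
\end{itemize}

Fix $x\in B_{KR}$ and a launch site $z$ within distance $5W$ of $x$. Stop the path in \eqref{tube} when its $\ell^\infty$-diameter reaches $2\nu$, and let $G\subseteq G_z$ be its closed $\rho$-neighborhood. Let $v$ be the largest probability, over $s$-controls, of reaching $G$ before leaving $B(x,C_2r)$. Here $C_2$ is a constant so large that all the rectangles used below lie in this ball. Then $\mathcal L_sv=0$ off $G$, and $v=1$ on a bar. We claim, for $t\leq1$, that
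\begin{equation}\label{glue}
v\geq t\mbox{ on a vertical bar at }y\ \Longrightarrow\ v\geq c_0t/2\mbox{ on a horizontal beam at }y,
\end{equation}
and that the same holds with the coordinates exchanged.

Let $\Gamma$ be the bar. Take the right-pointing rectangle $P$ given by (c), and its function $h$. The rectangle lies in the strip $|\xi_2-y_2|\leq\nu$. On its rear and its front, $|\xi_1-y_1|\geq L_1/2-2\mu>\nu+2\mu$. So $\Gamma$ separates the rear from the front in $\overline P$.

Let $O$ be the component of $P\setminus\Gamma$ containing the interior of the rear. We have $h=0$ on $\partial O\setminus\Gamma$, and $v\geq th$ on $\Gamma\cup G$. By comparison, $v\geq th$ in $O$. There is a path from the rear to the front along which $h>c_0/2$. Up to its first meeting with $\Gamma$, it satisfies $v\geq c_0t/2$. The left-pointing rectangle gives a similar path from the other side. Joining the two along $\Gamma$ proves \eqref{glue}.

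Apply \eqref{glue} alternately in the two directions, moving the center by at most $2\mu$ each time. Since $r/\mu=2000m$, the set $\{v\geq(c_0/2)^{Cm}\}$ contains beams of both kinds at any prescribed point within distance $Cr$ of $x$.

If $v(x)<t<1$, there is a path from $x$ to $\partial B(x,C_2r)$ along which $v<t$. An initial piece of it contains a bar, and this bar meets one of the beams. Hence $v(x)\geq(c_0/2)^{Cm}$. This bound does not depend on $W$, and $C_2r\leq R'$ for large $W$. \qed

\section{The large-scale Lipschitz estimate}\label{LE}

In this section, distances in $\Z^d$ are measured in the maximum norm, and lattice paths use nearest-neighbor steps. A set is \emph{$j$-connected} if it is connected by steps of length at most $j$. Its $j$-neighborhood is written $E^{+j}$, and its cardinality $|E|$. Put $k=d+4$ and $q=1/(4dk)$.

\subsection{Good cubes}
Call $z$ \emph{good} if the following holds for every nearest neighbor $z'$ and every $x\in Q_z$: under a suitable $s$-control, the diffusion from $x$ reaches $Q_{z'}$ before leaving $\bigcup\{Q_y:y\in\{z\}^{+k}\}$ with probability at least $1-q$. For $L>2\ell$, the range of dependence of these events is bounded in terms of $d$ alone.

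\begin{lem}\label{good}
For every $\zeta>0$ there is an integer $L>2\ell$ with $\Prob[0\mbox{ is good}]\geq1-\zeta$.
\end{lem}

\begin{proof}
Let $L=KR$, and apply Proposition~\ref{drift} with $(d+3)K$ in place of $K$. Let $y$ be the center of $Q_{z'}$. Repeat the steps of that proposition, always directed toward $y$, until $|X-y|\leq L/2$ or $|X-y|\geq(d+1)L$. Initially $|X-y|\leq dL$.

For large $K$, each step changes $|X-y|$ by at most $2R$ and lowers its mean by at least $\beta R/2$. So $\exp(c\beta|X-y|/R)$ is a supermartingale along the steps. The second stopping condition occurs first with probability at most $e^{-c\beta K}$, which is at most $q$ for large $K$.
\end{proof}

The number $\zeta$ will be chosen below in terms of $d$ and $\gamma$ only. With $L$ fixed, ellipticity gives constants $\pi_*,T>0$ with two properties. At a bad site, the probability in the definition above is still at least $\pi_*$. At every site, the expected time involved is at most $T$. Put $\pi_z=1-q$ for good $z$ and $\pi_z=\pi_*$ for bad $z$.

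Let $u$ satisfy \eqref{sub}; we may assume $\Lambda>0$. Put $w=-u/\Lambda$ and $m_z=\min_{Q_z}w$. Since $b$ is continuous, the mollifications of $w$ satisfy $\mathcal L_sw\leq1+o(1)$ locally uniformly. Apply It\^o's formula, starting from a minimum point of $w$ in $Q_z$. For every $\mu\leq\min_{\{z\}^{+k}}m$ and every neighbor $z'$ of $z$, we obtain
\begin{equation}\label{step}
\pi_z(m_{z'}-\mu)\leq m_z-\mu+T.
\end{equation}
Along a path $z_0,\dots,z_j$, if $\mu\leq\min m$ on $\{z_0,\dots,z_{j-1}\}^{+k}$, it follows that
\begin{equation}\label{steps}
m_{z_j}-\mu\leq(m_{z_0}-\mu+jT)\prod_{i<j}\pi_{z_i}^{-1}.
\end{equation}
The rest of the proof uses only these two inequalities.

\subsection{Islands}
Fix a small $\ep_0=\ep_0(d)>0$. Let $Y\geq0$ be the least number such that every finite $(2k+1)$-connected set $E$ with $\dist(0,E)\leq|E|$ contains at most $\ep_0|E|+Y$ bad sites. There are at most $C^j$ such sets of size $j$. For small $\zeta$, a union bound therefore gives
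\begin{equation}\label{Y}
\Prob[Y\geq t]\leq C\zeta^{ct},
\end{equation}
with $C$ and $c$ depending only on $d$. So $Y$ has an exponential moment of any prescribed order once $\zeta$ is small enough.

We use the following topological fact \cite{T}. If $E$ is finite and $1$-connected and $V$ is a nearest-neighbor component of its complement, then $V\cap E^{+1}$ is nearest-neighbor connected.

Consider the $1$-connected components of the $(2k+1)$-neighborhood of the bad set. A fixed proportion of the sites in each component are bad, so all components are finite. Fill in the finite nearest-neighbor components of the complement of each. The maximal sets so obtained are the \emph{islands}, and the remaining sites form the \emph{sea}. Let $U_I$ be the component whose filling is the island $I$. If $0\in I$, then $|U_I|\leq CY$; the same bound shows that maximal sets exist.

The boundary $\partial I=I^{+1}\setminus I$ is nearest-neighbor connected and lies in the sea. Hence the \emph{collar}
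\[
\Gamma_I:=\big(I\cap(\partial I)^{+(2k+1)}\big)\cup\big(I^{+k}\setminus I\big)
\]
is nearest-neighbor connected, consists of good sites, and has at most $C|U_I|$ elements.

For $z\in I$, let $\Theta_z$ be the minimum of $j\prod_{i<j}\pi_{z_i}^{-1}$ over all paths $z=z_0,\dots,z_j$ stopped on first leaving $I$. In the sea put $\Theta_z=1$. The next lemma is where $d\geq2$ is used in this section.

\begin{lem}\label{escape}
We have $\Theta_0\leq C'\exp(CY+C'\sqrt Y)$, where $C$ depends only on $d$ and $C'$ depends also on $\pi_*$.
\end{lem}

\begin{proof}
Let $0\in I$. The segment $\{0,\dots,|U_I|+1\}e_1$ ends to the right of all of $I$. Let $E$ be the union of this segment and of all $1$-connected bad clusters within distance $1$ of it. Then $E$ is $1$-connected, every site of $E^{+1}\setminus E$ is good, and $|E|\leq C(1+Y)$ by the definition of $Y$.

Let $N$ be the number of bad sites of $E$. The rays $ie_2+\{0,1,\dots\}e_1$ with $0\leq i\leq\sqrt N$ are disjoint, so one of them contains at most $\sqrt N$ of these sites. Going up to this ray and then along it, we get a path from $0$ to infinity through at most $2\sqrt N+1$ bad sites of $E$.

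By the topological fact, each finite excursion of this path outside $E$ can be replaced by a path in $E^{+1}\setminus E$. The final, infinite excursion can be replaced by a path in $E^{+1}\setminus E$ to the right neighbor of a rightmost site of $E$. That neighbor lies outside $I$. After erasing loops, the new path has length at most $3^d|E|$ and contains at most $2\sqrt N+1$ bad sites.
\end{proof}

Thus $\Theta_0$ has a finite moment of any prescribed order if $\zeta$ is small. By stationarity, so does $\Theta^*:=\sup_z\Theta_z/(1+|z|)$.

Put $\Theta_I=\max_I\Theta$ and $\mu_I=\min_{I^{+k}}m$. If the minimum $\mu_I$ is attained in $I$, apply \eqref{steps} along the optimal path from a minimizer. In every case we obtain
\begin{equation}\label{minp}
\min_{\Gamma_I}m\leq\mu_I+T\Theta_I.
\end{equation}
Now let $z\in I$, and traverse its optimal path backwards, starting from the last site in $I$. That site belongs to $\Gamma_I$. Using \eqref{steps} and \eqref{minp}, we get
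\begin{equation}\label{inside}
\osc_{I^{+k}}m\leq C\Theta_I\Big(\osc_{\Gamma_I}m+T\Theta_I\Big).
\end{equation}

\subsection{Proof of Theorem~\ref{LIP}}
A \emph{block} is an island or a single site of the sea. For a sea site $z$, put $D(z)=\max_{z'}(m_{z'}-m_z)$, the maximum being over nearest neighbors. For an island, put $D(I)=\osc_{\Gamma_I}m$. We show that a large value of $D$ on one block forces a large value on a lower block nearby.

We use a simple observation. If a path of at most $dk$ steps goes from a site with $m\geq\mu$ to a site with $m=\mu-t$, where $t>0$, then some step lowers $m$ by at least $t/dk$ and ends at a site with $m<\mu$.

First let the block be a sea site $z$. By \eqref{step},
\[
m_z-\min_{\{z\}^{+k}}m\geq\big((1-q)D(z)-T\big)/q.
\]
If $2D(z)-4T>0$, there is therefore a site $y\in\{z\}^{+k}$ with $m_y<m_z$ which has a neighbor higher by at least $2D(z)-4T$.

Next let the block be an island $I$, and put $\mu'=\min_{I^{+2k}}m$. Apply \eqref{steps} within $\Gamma_I$, from a minimizer to a maximizer. Together with \eqref{minp}, this gives
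\[
\mu_I-\mu'\geq2^{-|\Gamma_I|}D(I)-T|\Gamma_I|-T\Theta_I.
\]
If the right side is positive, there is a site $y\in I^{+2k}\setminus I^{+k}$ with $m_y<\mu_I$ which has a neighbor higher by at least $1/dk$ times that quantity.

In both cases $y$ is within distance $2k$ of the sea. So if $y$ lies in an island, then $y$ and its neighbor lie in the collar of that island. We take the block containing $y$ as the next block.

Starting from the block $S_0$ containing $0$, we obtain blocks $S_0,S_1,\dots$. They are distinct, because $\min_{S_j}m$ strictly decreases. They satisfy
\begin{equation}\label{rec}
D(S_{j+1})\geq2^{1-\nu_j}D(S_j)-t_j,
\end{equation}
and the construction continues as long as the right side is positive. For a sea site, $\nu_j=0$ and $t_j=4T$. For an island $I$, $\nu_j\leq C|U_I|$ and $t_j\leq T(|\Gamma_I|+\Theta_I)$.

Let $\Sigma_j$ be the sum of $|U_I|$ over the islands among $S_0,\dots,S_j$. These sets $U_I$, the sea sites among the blocks, and the sites $y$ chosen so far form a $(2k+1)$-connected set. It has at most $2(j+1)+\Sigma_j$ elements and at least $c\Sigma_j$ bad sites, and the definition of $Y$ applies to it. Hence $\Sigma_j\leq C\ep_0(j+1)+CY$. For small $\ep_0$ this yields
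\[
\sum_{i\leq j}\nu_i\leq\frac{j+1}2+CY,\qquad S_j\subseteq B_{C(j+1+Y)},\qquad t_j\leq CT\Theta^*(j+1+Y).
\]

Put $P_j=\prod_{i<j}2^{1-\nu_i}$, so that $P_j\geq2^{j/2-CY}$. By \eqref{rec},
\[
\frac{D(S_j)}{P_j}\geq D(S_0)-\sum_{i<j}\frac{t_i}{P_{i+1}}\geq D(S_0)-CT2^{CY}\Theta^*.
\]
If the last quantity were positive, the construction would never stop and $D(S_j)$ would grow exponentially. This contradicts the linear growth of $w$. Hence $D(S_0)\leq CT2^{CY}\Theta^*$.

Combining this with \eqref{inside}, we obtain
\[
m_{z'}-m_0\leq CT2^{CY}(\Theta^*)^2\qquad\mbox{for every neighbor $z'$ of }0.
\]
The constant in the exponent depends only on $d$. By \eqref{Y} and Lemma~\ref{escape}, the right side has a finite moment of order $\gamma$ when $\zeta$ is small. Summing its translates over the sites $|z|_\infty\leq1$ defines $\K$. \qed

\begin{proof}[Proof of Corollary~\ref{HIT}]
Let $u_\delta(x)=\inf E_x\int_0^\tau e^{-\delta t}dt$, the infimum being over $s$-controls. This function is bounded, nonnegative and zero on $\overline B_1$. Outside $\overline B_1$ it solves $\delta u-\Delta u-b\cdot Du+s|Du|=1$. Its kink on $\partial B_1$ is convex, so it satisfies \eqref{sub} with $\Lambda=1$.

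From $Q_0$, the diffusion hits $B_1$ before leaving $3Q_0$ with probability at least $c$. Hence $\max_{Q_0}u_\delta\leq C+(1-c)(\max_{Q_0}u_\delta+\K)$, and so $\max_{Q_0}u_\delta\leq C\K$. Summing Theorem~\ref{LIP} along a path of cubes gives $\E\sup_\delta u_\delta(x)\leq C(1+|x|)$.

As $\delta\downarrow0$, the functions $u_\delta$ increase to a solution $u\geq0$ of the equation with $\delta=0$. By It\^o's formula, the feedback $-sDu/|Du|$ satisfies $E_x\tau\leq u(x)$.
\end{proof}

\section{The proof of homogenization}\label{PH}

\subsection{The auxiliary problem}
For $\sigma\in[0,\frac12]$ define the convex Hamiltonian
\[
H_\sigma:=(1-\sigma)H-\sigma(b\cdot p+C_0+s).
\]
By \eqref{Hlow} and \eqref{Hlip},
\begin{equation}\label{Hsig}
\sigma s(1+|p|)\leq H-H_\sigma\leq C\sigma(1+|p|),\qquad H_\sigma\geq\tfrac s2|p|-b\cdot p-C.
\end{equation}
Fix $p\in\Rd$; constants may now depend on $|p|$. Let $v^\delta_\sigma$ be the unique bounded solution of
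\[
\delta v-\Delta v+H_\sigma(p+Dv,y,\omega)=0\quad\mbox{in }\Rd,
\]
and write $v^\delta=v^\delta_0$. These functions are stationary and $C^2$, and $|\delta v_\sigma^\delta|\leq C$.

Apply Theorem~\ref{LIP}, with $s/2$ and $\gamma=2d$, to $u=p\cdot y+v_\sigma^\delta$. The function $\max_{3Q_0}u-u$ is nonnegative in $3Q_0$, and its minimum over $Q_0$ is at most $C\K$. Moreover $|\Delta u|\leq C|Du|+C$. Harnack's inequality and the interior gradient estimate give $|Du|\leq C\K$ in $Q_0$. By stationarity,
\begin{equation}\label{grad}
|Dv^\delta_\sigma(y,\omega)|\leq C\K(\tau_z\omega)\qquad\mbox{for }|y-z|_\infty\leq1,\ z\in\Z^d.
\end{equation}
By the ergodic theorem and Morrey's inequality, the functions $x\mapsto\delta v^\delta(x/\delta)$ are almost surely locally equicontinuous as $\delta\to0$. Define
\[
\Hb(p):=\liminf_{\sigma\downarrow0}\ \liminf_{\delta\downarrow0}\ \E\big[-\delta v^\delta_\sigma(0)\big].
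\]

\begin{prop}\label{cell}
Almost surely, for all $p\in\Rd$ and $r>0$, $\delta v^\delta\to-\Hb(p)$ uniformly on $B_{r/\delta}$ as $\delta\to0$.
\end{prop}

\begin{proof}
\emph{Step 1: The upper bound.} Choose $\sigma_j,\delta_j\to0$ such that $v_j:=v^{\delta_j}_{\sigma_j}$ satisfies $\E[-\delta_jv_j(0)]\to\Hb(p)$. By \eqref{grad}, along a subsequence $Dv_j$ converges weakly in $L^{2d}_{\rm loc}(\Rd\times\Omega)$ to the gradient of a locally Lipschitz function $\chi$. This gradient is stationary and has mean zero over a unit cube. Any weak limit of $\delta_jv_j(0)$ is shift invariant by \eqref{grad}, and so equals $-\Hb(p)$. By convexity and \eqref{Hsig}, almost surely
\begin{equation}\label{subcor}
-\Delta\chi+H(p+D\chi,y,\omega)\leq\Hb(p)\quad\mbox{in the sense of distributions.}
\end{equation}
A function whose gradient is stationary, has mean zero and has a finite moment of order greater than $d$ is almost surely strictly sublinear. This is \cite[Lemma A.5]{AS}, applied after a uniform random shift of the origin. So $\chi(y)=o(|y|)$.

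Let $t>0$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. By Jensen's inequality, the mollifications $\chi_\ep$ satisfy \eqref{subcor} up to an error tending to zero locally uniformly. The function $\chi_\ep-t\langle y\rangle-v^\delta$ attains its maximum at a point $y_\ep$, which stays bounded as $\ep\to0$. At that point $-\delta v^\delta(y_\ep)\leq\Hb(p)+Ct+o(1)$. Comparing the values at $0$ and $y_\ep$, and letting $\ep\to0$, we get
\[
-\delta v^\delta(0)\leq\Hb(p)+Ct+\delta\Big(\sup_y\big(\chi-t\langle y\rangle\big)-\chi(0)+t\Big).
\]
Hence $\limsup_{\delta\to0}(-\delta v^\delta(0))\leq\Hb(p)$ almost surely.

\emph{Step 2: The lower bound.} Fix $t>0$. Choose $\sigma>0$ such that $\E[-\delta v^\delta_\sigma(0)]\geq\Hb(p)-t$ for all small $\delta$. Since $\delta v^\delta_\sigma$ is bounded, the events
\[
A_\delta=\{-\delta v^\delta_\sigma(0)\geq\Hb(p)-2t\}
\]
have probability bounded below.

If $\|\omega-\omega'\|\leq\eta:=\min\{\frac12,\sigma s/M\}$, then $H(\cdot,\cdot,\omega)\geq H_\sigma(\cdot,\cdot,\omega')$ by \eqref{Hlip} and \eqref{Hsig}. So $v^\delta(\cdot,\omega)\leq v_\sigma^\delta(\cdot,\omega')$. Apply Lemma~\ref{thr} to $A_\delta$ with $N=\lceil\delta^{-1/2}\rceil$. Outside an event of probability $\delta^{\kappa/2}$, there is $z$ with $|z|\leq2N$ and $-\delta v^\delta(z)\geq\Hb(p)-2t$.

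The Borel-Cantelli lemma and equicontinuity give $\liminf(-\delta v^\delta(0))\geq\Hb(p)-2t$ almost surely along $\delta=(1+t)^{-j}$. By comparison, $|\delta v^\delta-\delta'v^{\delta'}|\leq C|\delta'/\delta-1|$. Letting $t\to0$ and using Step 1, we conclude that $\delta v^\delta(0)\to-\Hb(p)$ almost surely.

\emph{Step 3: Uniformity.} We argue as in \cite{AS}. By Egoroff's theorem and the ergodic theorem, almost surely and for each $t>0$, the proportion of $z\in\Z^d\cap B_{r/\delta}$ with $|\delta v^\delta(z)+\Hb(p)|>t$ tends to zero. Equicontinuity makes the convergence uniform. By comparison, $\delta v^\delta$ is $M$-Lipschitz in $p$. So $\Hb$ is the limit of these functions for rational $p$, and the statement extends to all $p$ on a single event of full probability.
\end{proof}

\subsection{The proof of the main result}
The function $\Hb$ is $M$-Lipschitz by Step 3. It is convex, because the average of the functions $v^\delta$ for two slopes is a subsolution for the average slope.

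For \eqref{coer}, let $p\neq0$. By \eqref{subcor} and \eqref{Hlow}, the function $u=p\cdot y+\chi$ satisfies \eqref{sub} with $\Lambda=(\Hb(p)+C_0)_+$. Sum Theorem~\ref{LIP} over $j$ consecutive cubes along the $i$th axis. Since $\chi$ is strictly sublinear, dividing by $j$ and using the ergodic theorem gives $L|p_i|\leq\Lambda\E\K$. This proves \eqref{coer} for $p\neq0$, and the case $p=0$ follows by continuity. For \eqref{Geq} we have $C_0=0$, and $\Hb$ is positively homogeneous.

We finish with the perturbed test function method of Evans \cite{E}. Fix $\omega$ in the event of Proposition~\ref{cell}. Let $u^*$ and $u_*$ be the upper and lower half-relaxed limits of $u^\ep$. They are bounded on finite time intervals. They attain the initial datum, as one sees from the barriers $\psi\pm C_\psi t$, where $\psi$ is a smooth approximation of $u_0$.

Suppose that $u^*-\varphi$ has a strict local maximum at $(x_0,t_0)$, where $\varphi$ is smooth and $t_0>0$. Suppose also that $\varphi_t(x_0,t_0)+\Hb(p)>0$, where $p=D\varphi(x_0,t_0)$. Put
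\[
\varphi^\ep(x,t)=\varphi(x,t)+\ep v^\ep(x/\ep),
\]
with $v^\ep$ corresponding to this slope. By \eqref{Hlip} and Proposition~\ref{cell}, $\varphi^\ep$ is a strict supersolution of \eqref{HJ} in a fixed neighborhood of $(x_0,t_0)$ for all small $\ep$. In this neighborhood it converges uniformly to $\varphi-\Hb(p)$. Along a subsequence, $u^\ep-\varphi^\ep$ then has an interior local maximum, which is impossible.

So $u^*$ is a subsolution of \eqref{HJeff}. In the same way, $u_*$ is a supersolution. The comparison principle for \eqref{HJeff} gives $u^*=u_*=u$. \qed

\appendix
\section{Auxiliary lemmata}\label{A}

The first two lemmata use the following observation. Let $f$ depend on finitely many scalar coordinates of $\omega$ and be $1$-Lipschitz for $\|\cdot\|$, so that $\sum_i|\partial_if|\leq1$ almost everywhere. Put $F(t)=\Prob[f\leq t]$. Let $I_i(t)$ be the probability that the $i$th coordinate line through $\omega$ meets both $\{f\leq t\}$ and $\{f>t\}$. For every interval $J$, integration along these lines gives
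\[
\int_J\sum_iI_i(t)\,dt\leq\E\Big[\sum_i|\partial_if|;\ f\in J\Big]\leq\Prob[f\in J].
\]
Hence
\begin{equation}\label{russo}
F'(t)\geq\sum_iI_i(t)\qquad\mbox{for almost every }t.
\end{equation}

In the next proof, the averaging over translations follows Benjamini, Kalai and Schramm \cite{BKS}. The connection between $\ell^\infty$-Lipschitz functions and influences is that of Austin \cite{Au}.

\begin{lem}\label{thr}
For each $\eta\in(0,1)$ there is $\kappa\in(0,1)$ such that the following holds for all large $N$. If $A$ is a Borel set with $\Prob[A]\geq N^{-\kappa}$, then, outside an event of probability at most $N^{-\kappa}$, we have $\tau_{je_1}\omega\in A^\eta$ for some $|j|\leq2N$.
\end{lem}

\begin{proof}
By inner regularity, it suffices to treat closed sets with $\Prob[A]\geq\frac12N^{-\kappa}$. Such a set is the decreasing intersection of the cylinders over its finite-dimensional projections. By compactness, their closed $\eta$-neighborhoods decrease to $A^\eta$. So we may assume that $A$ is a closed cylinder. Put
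\[
g(\omega)=\min_{|j|\leq N}\dist(\tau_{je_1}\omega,A),\qquad f=\frac1N\sum_{j=1}^Ng\circ\tau_{je_1}.
\]
Both functions are $1$-Lipschitz. We have $f=0$ on $A$, and $f\leq\eta$ implies the desired conclusion. By stationarity, $\E|\partial_if|\leq1/N$ for each $i$.

Suppose that a coordinate line meets both $\{f\leq t\}$ and $\{f>t\}$, and that $f$ oscillates by at most $N^{-1/2}$ on it. Then $|f-t|\leq N^{-1/2}$ on the whole line. By Markov's inequality,
\[
\max_iI_i(t)\leq\Prob\big[|f-t|\leq N^{-1/2}\big]+N^{-1/2}.
\]
Integrating in $t$, we see that $\max_iI_i(t)\leq N^{-1/4}$ outside a subset of $[0,1]$ of measure at most $3N^{-1/4}$.

The influence inequality of Bourgain, Kahn, Kalai, Katznelson and Linial \cite{BKKKL}, in the form \cite[Theorem 2.3]{GJN}, holds for arbitrary events in a finite product space. It states that, for a universal $c>0$,
\[
\sum_iI_i(t)\geq cF(t)(1-F(t))\log\big(1/\max_iI_i(t)\big).
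\]
By \eqref{russo}, $\log(F/(1-F))$ increases by at least $\frac18c\eta\log N$ on $[0,\eta]$. Since $F(0)\geq\frac12N^{-\kappa}$, the choice $\kappa=\min\{c\eta/24,1/2\}$ gives $1-F(\eta)\leq N^{-\kappa}$.
\end{proof}

\begin{lem}\label{tree}
Let $Z\in[0,3]$ be the output of a randomized algorithm which reads, one at a time, coordinates of $\omega$ from a fixed finite set. Suppose that each coordinate is read with probability at most $\Phi$, and that $\phi=E[Z\mid\omega]$ is continuous. For $t_0>0$, let $A=\{\phi\geq\E\phi-t_0\}$. Then
\[
\Prob[\Omega\setminus A^\eta]\leq\exp(-t_0\eta/3\Phi).
\]
\end{lem}

\begin{proof}
Let $f=\dist(\cdot,A)$ and $B=\{f>t\}$ with $t\geq0$. Since $\phi<\E\phi-t_0$ on $B$, we have $\Cov(Z,1_B)\leq-t_0\Prob[B]$. The two-function inequality of \cite{OSSS} gives
\[
|\Cov(Z,1_B)|\leq3\Phi\sum_iI_i(t).
\]
We recall its proof. Let $i_1,\dots,i_T$ be the coordinates read, and let $\omega'$ be an independent environment. Let $\omega^j$ equal $\omega$ at $i_{j+1},\dots,i_T$ and $\omega'$ elsewhere. Then $(Z,\omega^0)$ has the law of $(Z,\omega)$, and $\omega^T=\omega'$. Given the auxiliary randomness and the first $j-1$ answers, $\omega^{j-1}$ has law $\Prob$, and $\omega^j$ arises from it by resampling the coordinate $i_j$. Summing over $j$ proves the inequality.

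By \eqref{russo}, $F'\geq t_0(1-F)/3\Phi$. Integrate over $[0,\eta]$.
\end{proof}

\begin{lem}\label{local}
Let $D$ be a ball containing $B(y,20\ell)$ and $B(z,10\ell)$. Consider two measurable drifts which are bounded by $M+1$ and agree outside $\overline B(z,\ell)$. Let $h,h'$ be the corresponding probabilities of hitting $\overline B(y,d)$ before $\partial D$. Then $h'\leq Ch$, where $C$ does not depend on $D$.
\end{lem}

\begin{proof}
By the maximum principle, it suffices to prove the bound on $\overline B(z,\ell)$. If $|z-y|\leq5\ell$, then $h\geq c$ there, and we are done.

Otherwise, let $f_1$ and $f_0$ be the probabilities that the first of the three sets $\overline B(y,d)$, $\partial D$, $\overline B(z,\ell)$ to be hit is $\overline B(y,d)$, respectively $\partial D$. They are the same for both drifts. By Harnack's inequality, each of them is comparable to a constant on $\partial B(z,2\ell)$.

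The maximum of $h$ over $\overline B(z,2\ell)$ is attained at a point $x$ of that sphere. There $h\leq f_1+(1-f_0-f_1)h$, that is, $h(x)\leq f_1(x)/(f_0(x)+f_1(x))$. The reverse inequality holds at a minimum point. The same applies to $h'$. So $h$ and $h'$ are comparable to the same constant on $\overline B(z,2\ell)$.
\end{proof}

Let $u_k\in\R^2$ be the unit vector at angle $\pi/8+k\pi/4$, for $1\leq k\leq4$. Any two of the lines $\R u_k$ are exchanged by a symmetry of $\Z^2$. For a continuous path $X$, let $w_k(t)$ be the length of the interval $u_k\cdot X[0,t]$.

\begin{lem}\label{path}
There is $c_*\in(0,1)$ such that the following holds for all large $m$. For a planar path from $x$, stopped on reaching $\partial B(x,r)$, at least one of these alternatives occurs:
\begin{enumerate}
\item[(i)] $w_k(t)\geq w_l(t)+r/10m$ for some $t$, $k$ and $l$;
\item[(ii)] there are $m$ nonoverlapping time intervals on each of which the path has diameter at least $c_*r$.
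\end{enumerate}
\end{lem}

\begin{proof}
Take $r=1$ and suppose that (i) fails. At the final time, $\max_kw_k\geq\cos(\pi/8)>0.9$. For $0\leq i\leq m$, let $t_i$ be the first time at which $\max_kw_k=\frac12+\frac i{5m}$. Each $w_k$ strictly increases between $t_i$ and $t_{i+1}$.

Suppose that $X[t_i,t_{i+1}]$ has diameter less than $c_*$. Then, for each $k$, there is a sign $\sigma_k$ such that $\sigma_ku_k\cdot(y-X_{t_i})\leq c_*$ for all $y\in X[0,t_i]$. If this were possible with $c_*$ and $1/m$ arbitrarily small, a Hausdorff limit would give a compact set $K\ni0$ with two properties. Its four widths are equal and positive, and it lies in the four half-planes $\{\sigma_ku_k\cdot y\leq0\}$.

The lines $u_k^\perp$ are again the lines $\R u_k$, so $K$ lies in one of the eight closed sectors which they determine. Rotate this sector onto $\{0\leq y_2\leq y_1\}$. Two of the four widths of $K$ are then $\max_Ky_1$ and $\max_K(y_1-y_2)/\sqrt2$. The second is strictly smaller than the first, a contradiction. So (ii) holds.
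\end{proof}

\end{document}
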